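\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newcommand{\tp}{\otimes}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Twists of compact groups]{Twists of compact groups and the
reflection equation over finite fields}
\author{Claude}
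\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every unitary 2-cocycle on the dual of a compact group is
induced from a closed subgroup with abelian identity component. Only such
groups can act on a factor ergodically with full multiplicity. Likewise, a
complex reductive group with a minimal Hopf 2-cocycle is a finite extension
of a torus.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a compact group or a complex affine algebraic group. A
{\em twist} of $G$ is a family of invertible operators
$J_{X,Y}\in\End(X\tp Y)$, natural in finite-dimensional $G$-modules $X,Y$,
equal to $1$ when $X$ or $Y$ is trivial, and such that
$$
J_{X\tp Y,W}(J_{X,Y}\tp1)=J_{X,Y\tp W}(1\tp J_{Y,W}).
$$
Twists are considered up to the equivalence
$J_{X,Y}\sim u_{X\tp Y}J_{X,Y}(u_X\tp u_Y)^{-1}$, with $u$ natural and
invertible. They are also called dual 2-cocycles or Hopf 2-cocycles. A twist
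deforms $G$ into a quantum group with the same representation category, and
it deforms the flip $P$ into an involutive Yang-Baxter operator $S=J^{-1}PJ$.

Unitary twists of compact groups arose in operator algebras. If a compact
group acts ergodically on a von Neumann algebra, then a simple module $X$
occurs there at most $\dim X$ times, \cite{HLS}. The action has {\em full
multiplicity} if this bound is attained for all $X$. Landstad \cite{La} and
Wassermann \cite{W2} showed that such actions correspond to classes of unitary
twists. This left the problem of finding the twists, and in particular of
deciding whether a non-abelian connected group can act in this way on a factor.
The algebraic form of the problem goes back to Etingof and Gelaki \cite{EG2}.
There, actions on factors are replaced by {\em minimal} twists, those for which
$J_{21}^{-1}J$ is a non-degenerate bilinear form on the function algebra
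$\Oc(G)$.

Twists are known for compact abelian groups \cite{OPT}, finite groups
\cite{Mo,EG1}, unipotent groups \cite{EG3}, and finite group schemes \cite{G1}.
Recently Gelaki \cite{G2} classified them for finite extensions of tori.
Wassermann \cite{W2,W3} treated some connected groups of small rank, among them
$SU(2)$ and $SU(3)$. For the $q$-deformed compact groups with $0<q<1$, all
unitary twists come from the maximal torus, by a theorem of Neshveyev and
Yamashita \cite{NY}. Their reduction to the maximal subgroup of Kac type gives
no information at $q=1$. To our knowledge, the problem has remained open even
for the series $SU(n)$. Here we prove, for all compact groups, that every
unitary twist comes from a subgroup with abelian identity component.

One step of our proof resembles the principle behind Mudrov's study \cite{Mu} of the reflection
equation (RE), see also \cite{KS,DM}. A numerical RE matrix $A$ is a character
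of a quadratic algebra, and the matrix $TAT^{-1}$ realizes functions on a
conjugacy class inside a quantum function algebra with generating matrix $T$.
In \cite{Mu}, the matrices $A$ are listed for the standard quantum $GL(n)$, and
the corresponding classes have large stabilizers. We work over a
finite field, with conjugation twisted by the Frobenius map. In that setting an RE
matrix exists by counting, and its class has a finite stabilizer. So every twist
acquires a finite support modulo a suitable prime, and this support can be
analyzed. The counting step is modeled on the argument of Lange and Stuhler
\cite{LS} for vector bundles.

\section{Result}
Let $G$ be an affine group scheme over a field. By a {\em fiber functor} for $G$
we mean an exact linear monoidal functor $F$ from finite-dimensional $G$-modules
to vector spaces {\em such that $\dim F(X)=\dim X$ for all $X$}. It need not
respect the flips. A twist is the same as a monoidal structure on the forgetful
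functor. We identify $F(X\tp Y)$ with $F(X)\tp F(Y)$ and put
$$
R_{X,Y}=P\circ F(P)\in\End F(X)\tp\End F(Y).
$$
For a twist, $R=J_{21}^{-1}J$. The operators $(\id\tp\xi)(R_{X,Y})$, where $\xi$
is a linear functional, will be called the entries of $R_{X,Y}$. Denote by
$E(X)\subset\End F(X)$ the algebra generated by these entries for all $Y$.

The matrices $R_{X,Y}$ are natural in $X$ and $Y$, and
$R_{X,Y\tp Y'}=(R_{X,Y'})_{13}(R_{X,Y})_{12}$. If $G\subset GL(V)$, then every
$G$-module is a subquotient of a sum of tensor powers of $V\oplus V^*$. In this
case $E(X)$ is generated by the entries of $R_{X,V\oplus V^*}$ alone.

\begin{definition}
A fiber functor is {\em dense} if $E(X)=\End F(X)$ for every simple $G$-module
$X$.
\end{definition}
\noindent
A minimal twist gives a dense functor. Indeed, a non-zero functional on
$\End(X)$ vanishing on $E(X)$ would give a non-zero matrix coefficient in the
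kernel of the form $R$.

Below, $G^0$ is the identity component of $G$. Reductive groups may be
disconnected, and compact groups are assumed metrizable.

\begin{thm}[Classification]
\label{main}
\
\begin{enumerate}
\item If a complex reductive group $G$ has a dense fiber functor, in particular
if it has a minimal twist, then $G^0$ is a torus.
\item If a compact group $K$ acts on a factor ergodically with full
multiplicity, then $K^0$ is abelian.
\item Every unitary twist of a compact group is unitarily equivalent to a twist
induced from a closed subgroup $L$ with abelian $L^0$. The corresponding ergodic
action is induced from a full multiplicity action of $L$ on a factor.
\end{enumerate}
\end{thm}

\begin{remark}
For Lie groups, the subgroups $L$ are finite extensions of tori. Thus the theorem
reduces the unitary problem to that class of groups. It also shows that the
twists described in \cite{G2} include all minimal twists of all reductive groups.
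\end{remark}

\section{Proof of the classification theorem}
The proof is divided into seven lemmas. The first one produces central elements
from RE matrices. The next four reduce a fiber functor modulo $p$ and attach to
it a finite group scheme $H$. The last two bound the dimensions of simple
$H$-modules independently of $p$.

A {\em Galois algebra} for $G$ is a non-zero associative unital $G$-algebra
$\Ac$, with coaction $\delta\colon\Ac\to\Ac\tp\Oc(G)$, for which the map
\begin{equation}
\label{can}
\Ac\tp\Ac\to\Ac\tp\Oc(G),\qquad a\tp b\mapsto(a\tp1)\delta(b),
\end{equation}
is bijective. We use two standard facts, valid over any field.
\begin{itemize}
\item Every fiber functor has the form $F(X)=(X\tp\Ac)^G$ for a Galois algebra
$\Ac$, the monoidal structure being given by the product of $\Ac$, \cite{Ul}.
\item (Descent.) For every $G$-equivariant right $\Ac$-module $N$, the action map
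$N^G\tp\Ac\to N$ is bijective, \cite{Sch}. In particular, $\Ac^G$ consists of
scalars.
\end{itemize}
Let $T_X\in\Hom\bigl(F(X),X\bigr)\tp\Ac$ be the matrix of the isomorphism
$F(X)\tp\Ac\to X\tp\Ac$. It is invertible and natural in $X$, and
$T_{X\tp Y}=T_{X,1}T_{Y,2}$, where the numerical subscripts indicate tensor
factors. The entries of all $T_X$ span $\Ac$. Hence, if $G\subset GL(V)$, the
entries of $T_{V\oplus V^*}$ generate $\Ac$. Naturality with respect to the flip
gives
\begin{equation}
\label{rtt}
T_{X,1}T_{Y,2}=T_{Y,2}T_{X,1}R_{X,Y},
\quad\mbox{that is,}\quad
T_{X,1}^{-1}T_{Y,2}T_{X,1}=T_{Y,2}R_{X,Y}^{-1}.
\end{equation}

\begin{lemma}
\label{l-re}
For a linear map $A\colon F(X)\to F(X')$, the matrix
$$
Z=T_{X'}AT_X^{-1}\in\Hom(X,X')\tp\Ac
$$
is $G$-invariant. Its entries commute with each other if and only if
\begin{equation}
\label{re}
R_{X',X'}A_1R_{X,X'}^{-1}A_2R_{X,X}=A_2R_{X',X}A_1.
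\end{equation}
They commute with the entries of $T_Y$ whenever
\begin{equation}
\label{int}
A_1R_{X,Y}=R_{X',Y}A_1.
\end{equation}
\end{lemma}
\begin{proof}
The matrix $Z$ represents a composition of equivariant maps of right
$\Ac$-modules, so it is invariant. Write $T=T_X$ and $T'=T_{X'}$. By (\ref{rtt}),
the products $Z_1Z_2$ and $Z_2Z_1$ are obtained from the two sides of (\ref{re})
by multiplying by $T'_2T'_1$ on the left and by $T_2^{-1}T_1^{-1}$ on the right.
Under condition (\ref{int}), we have
$$
Z_1T_{Y,2}=T'_1T_{Y,2}A_1R_{X,Y}^{-1}T_1^{-1}
=T'_1T_{Y,2}R_{X',Y}^{-1}A_1T_1^{-1}=T_{Y,2}Z_1,
$$
again by (\ref{rtt}).
\end{proof}

For $X=X'$ and $S=F(P)$, equation (\ref{re}) is the reflection equation
$SA_1SA_1=A_1SA_1S$. We shall take for $X$ and $X'$ two different Frobenius
twists of one module, so we first pass to positive characteristic.

Let $V$ be the vector representation of $GL_n$. A {\em word} is a tensor product
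of copies of $V$ and $V^*$; it makes sense over any ring. The passage from
tilting modules to all modules in the next proof uses an idea from the theory of
abelian envelopes, cf.\ \cite{CEH}.

\begin{lemma}
\label{l-red}
Let $F$ be a fiber functor for $GL_n$ over $\C$, and let $U$ be a finite direct
sum of words such that the $E(U)$-module $F(U)$ is semisimple. Given $N\geq n$,
there exist a finite field $\kappa$ of characteristic $p>N$ and a fiber functor
$\bar F$ for $GL_n$ over $\kappa$ with the following property: $\bar F(U)$ is a
direct sum of absolutely simple $E(U)$-modules, whose dimensions are those of the
simple summands of $F(U)$.
\end{lemma}
\begin{proof}
{\em Words.} By the fundamental theorems of invariant theory, \cite{DP}, the
morphisms between words over $\Z$ are generated, under sums, compositions and
tensor products, by the flips of two letters, the evaluation, and the
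coevaluation. The morphisms over any field are obtained from these by extension
of scalars.

Choose bases in $F(V)$ and $F(V^*)$; they give a basis in the image of every
word. Choose also a second basis in $F(U)$, adapted to a decomposition into
simple $E(U)$-modules. By Burnside's theorem, the matrix units of each summand
are polynomials in the entries of $R_{U,V\oplus V^*}$ restricted to that summand.
Let $\Lambda\subset\C$ be the ring generated by $1/N!$, the matrix elements of the
images of the generating morphisms, those of the transition matrix between the
two bases of $F(U)$ and of its inverse, and the coefficients of these polynomials.

The ring $\Lambda$ is finitely generated. Hence its quotient $\kappa$ by a maximal
ideal is a finite field, of characteristic $p>N$. Reduction of matrices gives a
monoidal functor $\bar F$ on words over $\kappa$. It extends to direct sums and
direct summands of words, and $\bar F(U)$ decomposes as required under the entries
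of $R_{U,V\oplus V^*}$. We have to extend $\bar F$ to a fiber functor.

{\em Tilting modules.} We refer to \cite[II.4 and II.E]{Ja} for their basic
properties. All words are tilting. Since $p>n$, the exterior powers of $V$ and
$V^*$ are summands of words, and therefore so is every indecomposable tilting
module $W$. Thus $\bar F$ is defined on all tilting modules.

Let us check that $\dim\bar F(W)=\dim W$. The module $W$ is the image of an
idempotent endomorphism of a word, defined over $\mathbb F_p$. Lift it to an
idempotent endomorphism $e$ over the ring $\Z_p$ of $p$-adic integers. Over $\C$,
words are semisimple and $F$ preserves dimensions, so $\tr F(\phi)=\tr\phi$ for
every integral endomorphism $\phi$ of a word. By linearity, $\tr F(e)=\tr e$ in the
completion $\hat\Lambda$ of $\Lambda$ at the chosen maximal ideal. This completion
is a local $\Z_p$-algebra containing $\Z$. The trace of an idempotent matrix over
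a local ring equals the rank of its reduction, whence the claim.

{\em Arbitrary modules.} Tilting modules have no higher extensions between them,
and they generate the bounded derived category $\mathcal D$ of finite-dimensional
$GL_n$-modules. So their bounded homotopy category is equivalent to $\mathcal D$,
as a monoidal triangulated category. Applying $\bar F$ termwise, we get a monoidal
triangulated functor from $\mathcal D$ to the derived category of vector spaces.

Let $X$ be a module and $\St_r$ the Steinberg module of highest weight
$(p^r-1)\rho$, where $\rho=(n-1,\ldots,1,0)$. The module $\St_r$ is tilting and is
induced from a character of a Borel subgroup. For large $r$, the weight
$(p^r-1)\rho+\nu$ is dominant for each weight $\nu$ of $X$. The tensor identity and
Kempf's vanishing theorem then give a good filtration of $X\tp\St_r$. The same
applies to the dual module, because $\St_r^*$ differs from $\St_r$ by a power of
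the determinant. So $X\tp\St_r$ is tilting for large $r$. Now the isomorphism
$$
\bar F(X)\tp\bar F(\St_r)\simeq\bar F(X\tp\St_r)
$$
shows that the cohomology of $\bar F(X)$ is concentrated in degree zero and has
dimension $\dim X$. Therefore $X\mapsto H^0\bar F(X)$ is exact and monoidal, and it
is the required fiber functor.
\end{proof}

In the next three lemmas, $G=GL_n$ and $F$ is a fiber functor over a finite field
$\kappa$ of characteristic $p$. We extend scalars to the algebraic closure $\kk$
of $\kappa$, keeping the notation $F$, $\Ac$, $E(X)$.

\begin{lemma}
\label{l-fin}
The Galois algebra $\Ac$ has a non-zero finite-dimensional quotient algebra.
\end{lemma}
\begin{proof}
Let $V^{(a)}$ be the representation $g\mapsto g^{(a)}=(g_{ij}^{p^a})$, and put
$Y=V\oplus V^*$. Choose bases defined over $\kappa$ in $F(Y)$ and in the spaces
$F(V^{(a)})$, all of which have dimension $n$. Then the operators $R_{V^{(a)},Y}$,
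$a\geq0$, are matrices of one size over a finite field. Two of them coincide, say
for $a<b$. In other words, (\ref{int}) has an invertible solution $A$ with
$X=V^{(a)}$ and $X'=V^{(b)}$.

The entries of $T_Y$ generate $\Ac$. By Lemma \ref{l-re} applied to $A$ and
$A^{-1}$, the entries of $Z$ and $Z^{-1}$ are central; in particular, $A$ solves
the reflection equation (\ref{re}). Thus $Z$ defines a $G$-equivariant algebra map
$\Oc(C)\to\Ac$ with central image, where $C$ is the variety of invertible matrices
with the action
$$
g\cdot y=g^{(b)}\,y\,(g^{(a)})^{-1}.
$$
This action is transitive by Lang's theorem, so the orbit map $G\to C$ of the
point $y=1$ is faithfully flat. The stabilizer scheme $H'$ of this point is given
by $g^{(b)}=g^{(a)}$ and is finite.

Let $\m_1\subset\Oc(C)$ be the ideal of the point $1$, and put $\Ac'=\Ac/\Ac\m_1$.
Since $\Ac$ is an equivariant $\Oc(C)$-module, its pull-back along the orbit map is
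$\Oc(G)\tp\Ac'$. Hence $\Ac'\neq0$. The map (\ref{can}) induces an isomorphism
$\Ac'\tp\Ac\to\Ac'\tp\Oc(G)$ of left $\Ac'$-modules. For $f\in\m_1$, the image of
$\delta(f)$ in $\Ac'\tp\Oc(G)$ is the scalar function $g\mapsto f(g^{-1}\cdot1)$,
and such functions generate the ideal of $H'$. Passing to quotients, we find
$$
\Ac'\tp\Ac'\simeq\Ac'\tp\Oc(H').
$$
The free left $\Ac'$-module $\Ac'\tp\Ac'$ is thus finitely generated, which means
that $\dim\Ac'<\infty$.
\end{proof}

Consequently, $\Ac$ has a quotient $\Mc=\Ac/\m$ which is a full matrix algebra over
$\kk$. Let $H\subset G$ be the scheme-theoretic stabilizer of $\m$. The next lemma
is close to the description of twists of finite groups and finite group schemes in
\cite{Mo,G1}; we give a direct proof.

\begin{lemma}
\label{l-gal}
The group scheme $H$ is finite, and $\Mc$ is a Galois algebra for $H$.
\end{lemma}
\begin{proof}
Put $\Oc=\Oc(G)$ and let $\bar\delta\colon\Ac\to\Mc\tp\Oc$ be induced by $\delta$.
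The ideal of $H$ is the smallest ideal $I\subset\Oc$ with
$\bar\delta(\m)\subset\Mc\tp I$. The map (\ref{can}) induces a bijection
$\Mc\tp\Ac\to\Mc\tp\Oc$, which takes $\Mc\tp\m$ onto
$$
\mathcal L=\Mc\,\bar\delta(\Ac)\bar\delta(\m)=(\Mc\tp\Oc)\bar\delta(\m).
$$
The quotient $Q=(\Mc\tp\Oc)/\mathcal L$ has dimension $(\dim\Mc)^2$. It carries
three commuting actions: that of $\Oc$, the left action of $\Mc$, and the right
action of $\Ac/\m=\Mc$ through $\bar\delta$. As $\Mc$ is a matrix algebra,
$Q\simeq\Mc\tp Q_0$ for a finite-dimensional $\Oc$-module $Q_0$.

Being a quotient of $\Mc\tp\Oc$, the module $Q$ has fibers of dimension at most
$\dim\Mc$. So the fibers of $Q_0$ have dimension at most one, and $Q_0\simeq\Oc/I$
for some ideal $I$, by Nakayama's lemma. Then $Q$ is a quotient of $\Mc\tp\Oc/I$
of the same dimension, that is, $\mathcal L=\Mc\tp I$. It follows that $I$ is the
ideal of $H$ and that (\ref{can}) induces a bijection
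$\Mc\tp\Mc\to\Mc\tp\Oc(H)$.
\end{proof}

\begin{lemma}
\label{l-sub}
For every $G$-module $X$, there is a bijection between $H$-submodules of $X$ and
$E(X)$-submodules of $F(X)$ which preserves dimensions and inclusions.
\end{lemma}
\begin{proof}
The sub-bimodules of the $\Mc$-bimodule $X\tp\Mc$ are the spaces $X'\tp\Mc$, where
$X'\subset X$ is a subspace. Such a space is $H$-stable exactly when $X'$ is.

On the other hand, $T_X$ identifies $X\tp\Mc$ with $F(X)\tp\Mc$ as an
$H$-equivariant right $\Mc$-module. By Lemma \ref{l-gal} and descent, the
equivariant right submodules are the spaces $N\tp\Mc$, where $N\subset F(X)$ is a
subspace. By (\ref{rtt}), left multiplication by the entries of $T_Y$ is now given
by the matrix $T_{Y,2}R_{X,Y}^{-1}$. Since $T_Y$ is invertible, $N\tp\Mc$ is a left
submodule if and only if $R_{X,Y}$ preserves $N\tp F(Y)$ for all $Y$. This means
that $N$ is $E(X)$-stable.
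\end{proof}

We now study a finite subgroup scheme $H\subset GL_n$ which has a matrix algebra
$\Mc$ as a Galois algebra. Let $\kk H=\Oc(H)^*$ be its group algebra. Dualizing
the isomorphism (\ref{can}) of left $\Mc$-modules, we obtain, for linearly
independent $h_i\in\kk H$ and arbitrary $m_i\in\Mc$, the implication
\begin{equation}
\label{ind}
\sum_i h_i(a)\,m_i=0\ \mbox{ for all }a\in\Mc
\quad\Longrightarrow\quad m_i=0\ \mbox{ for all }i.
\end{equation}
Two more facts will be needed.
\begin{itemize}
\item[(a)] There is a constant $j(n)$ such that every finite subgroup
$\Gamma_0\subset GL_n(\kk)$ has normal subgroups
$\Gamma_3\subset\Gamma_2\subset\Gamma_1$ with the following properties:
$[\Gamma_0:\Gamma_1]\leq j(n)$; $\Gamma_1/\Gamma_2$ is a direct product, possibly
empty, of finite simple groups of Lie type in characteristic $p$;
$\Gamma_2/\Gamma_3$ is abelian of order prime to $p$; and $\Gamma_3$ is a
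$p$-group. This is a theorem of Larsen and Pink \cite[Theorem 0.2]{LP}.
\item[(b)] If $p$ is large enough in terms of $n$, then every Lie subalgebra
$\h\subset gl_n(\kk)$ with $\tr(xy)=0$ for all $x,y\in[\h,\h]$ is triangular in some
basis. Indeed, for fixed $n$ this is a first-order statement about algebraically
closed fields. It holds in characteristic zero by the theorems of Cartan and Lie,
hence in all large characteristics.
\end{itemize}
Fix $N(n)\geq\max\{n,j(n),5\}$ such that (b) holds for $p>N(n)$. In the next two
lemmas we assume that
\begin{equation}
\label{hyp}
p>N(n),\quad\mbox{and the $H$-modules $V$ and $(V\tp V^*)^{\tp2}$ are semisimple.}
\end{equation}

\begin{lemma}
\label{l-con}
The identity component $H^0$ is diagonalizable.
\end{lemma}
\begin{proof}
The Lie algebra $\h\subset V\tp V^*$ of $H$ acts on $\Mc$ by derivations. They are
inner, so $x(a)=[\tilde x,a]$, where $\tilde x\in\Mc$ is determined by $x\in\h$ up
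to adding a scalar. Hence $x\tp y\mapsto[\tilde x,\tilde y]$ is a well-defined
$H$-equivariant map $\h\tp\h\to\Mc$. By (\ref{hyp}), the module $\h\tp\h$ is
semisimple, so the bracket $\h\tp\h\to[\h,\h]$ has an equivariant section.
Composing the two, we get an equivariant linear map
$$
\mu\colon[\h,\h]\to\Mc,\qquad \mu(x)a=x(a)+a\mu(x).
$$

The module $[\h,\h]$ is semisimple too. Choose in it an $H$-stable complement to
the kernel of the form $\tr(xy)$ restricted to $[\h,\h]$, and let $x_1,\ldots,x_r$
be an orthonormal basis of this complement. The element $c=\sum_i\mu(x_i)^2$ is
$H$-invariant, hence a scalar. Therefore
$$
0=ca-ac=\sum_i x_i^2(a)+2\sum_i x_i(a)\mu(x_i)\quad\mbox{for all }a\in\Mc.
$$
Suppose $r>0$. The elements $\sum_ix_i^2,x_1,\ldots,x_r$ are linearly independent in
the restricted enveloping algebra of $\h$, because $p>2$. That algebra is a
subalgebra of $\kk H$, so we have a contradiction with (\ref{ind}). Thus the trace
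form vanishes on $[\h,\h]$, and $\h$ is triangular by (b).

Let $B\subset\End(V)$ be the unital associative algebra generated by $\h$. It is
$H$-stable. So is its radical $B_+$, which coincides with the kernel of the trace
form on $B$ since $p>n$. If $V'\subset V$ is a simple $H$-submodule, then $B_+V'$ is
a proper $H$-submodule of $V'$, hence zero. As $V$ is semisimple, $B_+=0$. A
semisimple algebra of triangular matrices is commutative and diagonalizable, so the
restricted Lie algebra $\h$ is toral. A connected finite group scheme over $\kk$ with
toral Lie algebra is diagonalizable, see \cite[IV, \S3]{DG} or \cite{Ma}.
\end{proof}

\begin{lemma}
\label{l-bound}
Every simple $H$-module has dimension at most $n!\,j(n)$.
\end{lemma}
\begin{proof}
We have $H=H^0\rtimes\Gamma$, where $\Gamma=H(\kk)$. The character group $\Xi$ of
$H^0$ is a finite abelian $p$-group generated by the weights of $V$. The group
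$\Gamma$ permutes these weights. The kernel $\Gamma_0$ of this action has index at
most $n!$ and commutes with $H^0$.

The largest normal $p$-subgroup of $\Gamma_0$ is normal in $H$. Its invariants in
each simple summand of $V$ form a non-zero $H$-submodule, so it acts trivially on
$V$. Hence $\Gamma_3=1$ in (a). Since $p>N(n)$, the group $\Gamma_0$ has no
composition factor of order $p$.

For $g\in\Gamma_0$, the solutions $u\in\Mc$ of the equations $ua=g(a)u$, $a\in\Mc$,
form a line spanned by an invertible element $u_g$. By (\ref{ind}), the elements
$u_g$ are linearly independent. The action of $H^0$ is a $\Xi$-grading of $\Mc$
preserved by $g$, so $u_g$ is homogeneous. Its degree defines a homomorphism
$\Gamma_0\to\Xi$, which is trivial by the previous paragraph. Thus all $u_g$ are
$H^0$-invariant.

If $g$ has order $p$, then $u_g^p$ is a non-zero scalar. As $p$-th roots in $\kk$
exist and are unique, there is exactly one normalization with $u_g^p=1$. With this
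normalization, $\gamma(u_g)=u_{\gamma g\gamma^{-1}}$ for $\gamma\in\Gamma$. So the
sum of the $u_g$ over all $g\in\Gamma_0$ of order $p$ is $H$-invariant, hence a
multiple of $u_1$. By linear independence, the sum is empty. Therefore $p$ does not
divide the order of $\Gamma_0$, and $\Gamma_1=\Gamma_2$.

The subgroup $H^0\times\Gamma_2$ is diagonalizable, so it preserves a line in any
given simple $H$-module. This line has at most $[\Gamma:\Gamma_2]\leq n!\,j(n)$
translates under $\Gamma$. They are $H^0$-stable, so they span the module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em Statement 1.} Let $F$ be a dense fiber functor for a reductive group
$G\subset GL_n(\C)$, and let $X$ be a simple $G$-module. It is a summand of some
word $U_X$. Put
$$
U=V\oplus(V\tp V^*)^{\tp2}\oplus U_X.
$$
By density, a decomposition of $U$ into simple $G$-modules gives a decomposition of
$F(U)$ into simple $E(U)$-modules, one of which has dimension $\dim X$. Composing
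$F$ with restriction, we regard it as a fiber functor for $GL_n$. This does not
change $E(U)$.

Apply Lemma \ref{l-red} with $N=N(n)$, and then Lemmas \ref{l-fin}--\ref{l-sub}. We
obtain a finite group scheme $H$ with a matrix Galois algebra, such that the
$H$-module $U$ is semisimple and has a simple summand of dimension $\dim X$.
Condition (\ref{hyp}) holds, so $\dim X\leq n!\,j(n)$ by Lemma \ref{l-bound}. The
prime $p$ depends on $X$, but the bound does not. A reductive group whose simple
modules have bounded dimension has a torus as its identity component.

{\em Statements 2 and 3.} Let $K$ act on a von Neumann algebra $\Nc$ ergodically
with full multiplicity. We recall the following from \cite{W1,W2,La}, see also
\cite{BDV}. The functor $F(X)=(X\tp\Nc)^K$ is a unitary fiber functor. Its Galois
algebra, for the complexification of $K$, is the weakly dense algebra of $K$-finite
vectors of $\Nc$. This gives a bijection between isomorphism classes of such actions
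and unitary equivalence classes of unitary twists. Furthermore, every ergodic action
is induced from an ergodic action of a closed subgroup $L$ on a factor $\Nc_0$.

In our case $F(X)=(X\tp\Nc_0)^L$, so $F$ factors through restriction to $L$. Every
simple $L$-module occurs in a $K$-module, and the multiplicity bound of \cite{HLS}
forces the action on $\Nc_0$ to have full multiplicity. Thus Statement 3 for $K$
follows from Statement 2 for its closed subgroups.

Suppose that $\Nc$ is a factor. We claim that $F$ is dense. The operator $R_{X,Y}$
is unitary, and its inverse lies in the finite-dimensional algebra
$E(X)\tp\End F(Y)$. So $E(X)$ is a $*$-algebra. Let $X$ be simple and let $A$ commute
with $E(X)$. By Lemma \ref{l-re}, the matrix $T_XAT_X^{-1}$ is invariant and has
central, hence scalar, entries. By Schur's lemma it is a multiple of the identity,
and then so is $A$. The double commutant theorem gives $E(X)=\End F(X)$. Together
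with Statement 1, this proves Statements 2 and 3 for Lie groups.

Now let $K$ be arbitrary, $\Nc$ still being a factor. Let $K_1\subset U(m)$ be a Lie
quotient of $K$ and $X$ a simple $K_1$-module. By density, the entries of $R_{X,Y}$
generate $\End F(X)$ for some $K$-module $Y$. Take a Lie quotient $K_2$ of $K$
through which both $K\to K_1$ and $Y$ factor. On $K_2$-modules, $F$ factors through
restriction to a subgroup $L\subset K_2$ such that $L^0$ is a torus. An
$L$-submodule of $X$ gives a subspace of $F(X)$ of the same dimension, stable under
the entries of $R_{X,Y}$. Hence $X$ is simple over $L$.

The image of $L$ in $U(m)$ has the form $D\Phi$, with $D$ a normal torus and $\Phi$
a finite subgroup. The finite groups $D[r!]\Phi$, where $D[r!]$ is the
$r!$-torsion of $D$, increase with $r$ and have dense union. So $X$ is simple over
one of them, and Jordan's theorem bounds $\dim X$ in terms of $m$ alone. It follows
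that $K_1^0$ is abelian. Since Lie quotients separate the points of $K$, the group
$K^0$ is abelian.
\end{proof}

\section{Structure of solutions}
Theorem \ref{main} tells us which algebras carry ergodic actions of full
multiplicity. By a non-commutative torus we mean the von Neumann algebra of a
lattice, possibly zero, twisted by a scalar 2-cocycle.

\begin{propn}
Every full multiplicity ergodic action of a compact Lie group is induced from an
action of a closed subgroup on a matrix algebra over a non-commutative torus.
\end{propn}
\begin{proof}
Let $L$ act on a factor $\Nc_0$ as in Statement 3 of the theorem. The finite group
$L/L^0$ acts ergodically on $\Nc_0^{L^0}$, so this algebra is finite-dimensional.
Let $e,e'$ be minimal projections in it. Since $\Nc_0$ is a factor, $e'\Nc_0e$
contains a non-zero $L^0$-weight vector $x$. Then $x^*x\in\C e$ and $xx^*\in\C e'$,
so $e$ and $e'$ are equivalent. Hence $\Nc_0\simeq\Mat_m(e\Nc_0e)$ for some $m$. The
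torus $L^0$ acts ergodically on $e\Nc_0e$, and such an algebra is the twisted group
algebra of a lattice of characters of $L^0$, \cite{OPT}.
\end{proof}

Woronowicz \cite{Wo} asked for all compact quantum groups with the same fusion
rules and dimensions as $SU(n)$. Those not of Kac type were classified in
\cite{NY}. The remaining ones have the following form.

\begin{propn}
Let $\mathbb G$ be a compact quantum group of Kac type with the fusion rules and
dimensions of $SU(n)$. Then $\Oc(\mathbb G)$ is obtained by deforming
$\Oc\bigl(U(n)\bigr)$ with a unitary twist of a finite extension of a torus
$L\subset U(n)$ and setting the determinant equal to $1$.
\end{propn}
\begin{proof}
By \cite{KW,Jo}, the representation category of $\mathbb G$ is unitarily equivalent
to that of $SU_q(n)$, $0<q\leq1$, with the associator multiplied by a 3-cocycle on
the grading group $\Z/n\Z$. The Kac condition gives $q=1$. The pull-back of this
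cocycle to $\Z$ is a coboundary. So restriction from $U(n)$ to $SU(n)$ yields a
unitary monoidal functor from $U(n)$-modules to representations of $\mathbb G$.

Composing it with the forgetful functor, we get a unitary twist $J$ of $U(n)$ and a
map of Hopf $*$-algebras $\Oc\bigl(U(n)\bigr)^J\to\Oc(\mathbb G)$ sending $\det$
to $1$. The span of the matrix coefficients of the simple modules with highest
weights $(\lambda_1,\ldots,\lambda_{n-1},0)$ is mapped bijectively onto
$\Oc(\mathbb G)$. Its products with the powers of $\det$ span the source, so the
kernel is generated by $\det-1$. It remains to apply Theorem \ref{main} to $J$.
\end{proof}

The following examples show the limits of Theorem \ref{main}.
\begin{enumerate}
\item The torus $\Tb^2$ acts with full multiplicity on the irrational rotation
factor $\Nc_\theta$, and the Klein four-group in $SO(3)$ does so on $\Mat_2(\C)$.
Thus $L$ need not be finite, and it need not lie in a maximal torus.
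\item Let $L=(\Tb^2\rtimes\Z/2\Z)\times\Z/2\Z$, where the first group of order two
inverts $\Tb^2$. Let $L$ act on $\Nc_\theta\tp\Mat_2(\C)$, on the first factor
through $\Tb^2\rtimes\Z/2\Z$ and on the second through the Klein group $L/L^0$.
This action is ergodic. Every weight of $\Tb^2$ occurs four times, as in the regular
representation, so the multiplicity is full. Here $L^0$ is not central in $L$.
\item The Jordanian twist of the group of affine transformations of the line is
minimal, cf.\ \cite{EG2}. So reductivity cannot be dropped in Statement 1.
\end{enumerate}

\begin{remark}
The equality $\dim F(X)=\dim X$ is what keeps the size of the matrices in Lemma
\ref{l-fin} fixed. Ergodic actions of smaller multiplicity do not give fiber
functors, and our argument does not decide whether a simple compact Lie group has
such an action on a factor of type $\mathrm{II}_1$. For $SU(2)$ the answer is
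negative, \cite{W3}.
\end{remark}

\end{document}
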